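# Rigidity of the moduli stack of smooth curves and of the Torelli morphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tau:\mathcal M_g\to\mathcal A_g$ be the Torelli morphism, $g\ge3$. We prove that $H^i(\mathcal M_g,\tau^*T_{\mathcal A_g})$ and $H^i(\mathcal M_g,T_{\mathcal M_g})$ vanish for all $i\le g-3$, and that both are infinite-dimensional for $i=g-2$. For $g\ge4$, the Torelli, Prym, spin-Torelli and covering morphisms are rigid even when their source and target are allowed to deform. We also determine all $(g,n)$ for which $\mathcal M_{g,n}$ is infinitesimally rigid.

## 1. Introduction

Our results are over $\mathbb C$, and all cohomology is algebraic.

### Previous results

Codogni, González-Alonso and Torelli [CGT] proved that $H^0(\mathcal M_g,\tau^*T_{\mathcal A_g})=0$ for $g\ge3$. Thus $\tau$ has no nontrivial first-order deformation *with fixed source and target*. They proved the same for the Prym morphism $\mathcal R_g\to\mathcal A_{g-1}$, the spin-Torelli morphism $\mathcal S_g\to\mathcal N_g$, and the morphisms to $\mathcal M_h$ defined by characteristic coverings. Cheng [Ch] extended the Torelli case to positive characteristic. Global uniqueness theorems for period and Prym maps are due to Farb [Fa], Serván [Se], Zhong [Zh] and Morris [Mr]. All these results keep the source and target fixed.

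Hacking [Ha] proved that the proper stack $\overline{\mathcal M}_{g,n}$ is rigid; see also [FM]. This does not settle the open case, where cohomology classes may have poles of any order along the boundary. The rigidity of $\mathcal M_g$, $\mathcal M_{g,n}$, $\mathcal R_g$ and $\mathcal S_g$ is recorded as unknown in [CGT, §1], and I know of no later solution.

### New results

The main theorem of [CGT] is the case $i=0$ of the first equality below.

**Theorem A.** *For $g\ge3$,*
$$H^i(\mathcal M_g,\tau^*T_{\mathcal A_g})=0\quad\text{and}\quad H^i(\mathcal M_g,T_{\mathcal M_g})=0\qquad\text{for all } i\le g-3 .$$
*Both groups are infinite-dimensional for $i=g-2$.*

Call a morphism $Y\to Z$ *absolutely rigid* if each of its deformations over a local Artin $\mathbb C$-algebra is trivial, where $Y$ and $Z$ are also allowed to deform flatly.

**Theorem B.** *For $g\ge4$, the Torelli, Prym and spin-Torelli morphisms are absolutely rigid. So is every quasi-finite morphism from a finite étale cover of $\mathcal M_g$ to some $\mathcal M_h$, and in particular every covering morphism. For $g=3$, the Torelli morphism is not absolutely rigid.*

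**Theorem C.** *Let $2g-2+n>0$. Then $H^1(\mathcal M_{g,n},T)\neq0$ if and only if either $(g,n)=(3,0)$, or $g=2$ and $n\ge2$. In all other cases $\mathcal M_{g,n}$ is infinitesimally rigid.*

These follow from two general theorems.

**Theorem D.** *Let $g\ge3$ and let $F\ne0$ be any vector bundle on $\mathcal M_g$. Then $H^i(\mathcal M_g,F)$ is finite-dimensional for $i<g-2$ and infinite-dimensional for $i=g-2$.*

This is an analogue of Lan's higher Koecher principle [La]. It also strengthens the theorem of Fullarton and Putman [FP] that the coherent cohomological dimension of $\mathcal M_g$ is at least $g-2$.

**Theorem E.** *Let $g\ge2$ and let $Y\to\mathcal M_{g,n}$ be a finite étale cover. Put $q=g-2$ if $n=0$, and $q=g-1$ if $n\ge1$.*

1. *For every ample line bundle $A$ on $Y$, we have $H^j(Y,\Omega^i_Y\otimes A^{-1})=0$ for $i+j<q$.*
2. *For every quasi-finite $\phi:Y\to\mathcal M_{h,m}$ with $h\ge2$, we have $H^i(Y,\phi^*T_{\mathcal M_{h,m}})=0$ for $i<q$. In particular $H^i(Y,T_Y)=0$ for $i<q$.*
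3. *Let $C'$ be an abelian étale cover, possibly the identity, of the universal curve over $Y$, with connected fibres over $Y$. Let $\mathbb E$ be the Hodge bundle of $C'/Y$. Then $H^i(Y,\mathbb E^\vee\otimes\mathbb E^\vee)=0$ for $i<g-2$.*

We make no claim about the Jacobians of non-abelian covers, another question raised in [CGT].

### Method

We first prove an asymptotic vanishing theorem by removing the boundary strata of $\overline{\mathcal M}_g$ one at a time. The bound $g-2$ comes from the identity $c+\sum_v(g_v-1)=g-1$ for a stable graph with $c$ edges. The argument of Deligne, Illusie and Raynaud [DI] then turns asymptotic vanishing into exact vanishing in characteristic $p$. A bound on pole orders lets us return to characteristic zero.

The use of the positivity of $\psi$-classes, and the passage from the tangent bundle to a line bundle on the universal curve, follow Hacking [Ha]. Induction over the boundary is familiar from [AC].

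## 2. Serre depth

### Conventions

Let $k$ be an algebraically closed field. An *orbifold* is a smooth, separated, equidimensional, tame Deligne–Mumford stack of finite type over $k$ that has a quasi-projective coarse space and a generating sheaf. A *generating sheaf* is a vector bundle whose fibre at each point contains every irreducible representation of the stabilizer. Generating sheaves are preserved by representable pullback and by exterior products.

In characteristic zero, a generating sheaf exists automatically [Kr, OS]. Moreover, every orbifold then admits a finite flat surjection from a smooth quasi-projective scheme [KV].

A line bundle is *ample* if a positive power descends to an ample bundle on the coarse space. It is *semiample* if a positive power is globally generated. Ampleness is preserved by quasi-finite pullback and by affine pullback. If $G$ is generating and $L$ is ample, then every coherent sheaf is a quotient of some $(G\otimes L^{-m})^{\oplus a}$ [OS].

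A *cover* is a proper, quasi-finite, surjective morphism $u:V\to U$ of orbifolds of the same dimension, not necessarily representable. It is flat, and by tameness $u_*$ is exact and preserves vector bundles. We require the rank of $u_*\mathcal O_V$ to be invertible in $k$. The trace then makes $H^i(U,F)$ a direct summand of $H^i(V,u^*F)$.

We write $H^{<q}(F)=0$ if $H^i(F)=0$ for all $i<q$. Two elementary facts will be used repeatedly.

**(R)** If $0\to F\to P^0\to P^1\to\cdots$ is exact and $H^{<q}(P^j)=0$ for $j<q$, then $H^{<q}(F)=0$. The same holds with "finite-dimensional" in place of "zero".

**(K)** Let the line bundle $M$ be generated by $r$ sections. If $H^{<q}(F\otimes M^j)=0$ for $0\le j<r$, then $H^{<q}(F\otimes M^{-t})=0$ for all $t\ge0$.

To prove (K), tensor the exact Koszul complex $0\to\mathcal O\to M^{\oplus r}\to\dots\to M^r\to0$ with $F\otimes M^{-t}$. Then use (R) and induction on $t$.

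**Definition.** An orbifold $U$ has *Serre depth at least $q$*, written $\operatorname{sd}U\ge q$, if there are a generating sheaf $G$ and an ample line bundle $L$ such that $H^{<q}(U,G^\vee\otimes L^{-m})=0$ for all $m\gg0$.

If $U$ is proper, then $\operatorname{sd}U\ge\dim U$. Indeed, the pushforward of $G^\vee$ to the projective coarse space is maximal Cohen–Macaulay, so Serre duality and Serre vanishing apply.

**Lemma 2.1.** *Suppose $\operatorname{sd}U\ge q$. Let $F$ be a vector bundle, $A$ an ample line bundle, and $B_1,\dots,B_s$ semiample line bundles. There is $a_0$ such that*
$$H^{<q}\bigl(U,F\otimes A^{-a}\otimes B_1^{-b_1}\otimes\dots\otimes B_s^{-b_s}\bigr)=0\qquad\text{for all } a\ge a_0,\ b_j\ge0 .$$

*Proof.* Take $G$ and $L$ as in the definition. We may assume that $L$ descends to the coarse space. For any vector bundle $P$, resolve $P^\vee$ on the left by sums of bundles $G\otimes L^{-m_j}$ and dualize. By (R),
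$$H^{<q}(P\otimes L^{-m})=0\quad\text{for } m\gg0. \tag{1}$$

Choose $e>0$ such that $M_0=A^e\otimes L^{-1}$ and $M_j=B_j^e$ for $j\ge1$ are globally generated, say $M_j$ by $r_j$ sections. Put $t_0=\lfloor a/e\rfloor$ and $t_j=\lfloor b_j/e\rfloor$. The bundle in the statement is then
$$F'\otimes L^{-t_0}\otimes M_0^{-t_0}\otimes\dots\otimes M_s^{-t_s},$$
where $F'$ belongs to a fixed finite set of bundles.

Apply (1) to the finitely many bundles $P=F'\otimes\bigotimes_jM_j^{l_j}$ with $0\le l_j<r_j$. For large $t_0$, all of them satisfy $H^{<q}(P\otimes L^{-t_0})=0$. Now apply (K) to $M_0,\dots,M_s$ in turn. ∎

**Lemma 2.2.** *Suppose $\operatorname{sd}U\ge q$.*

1. *If $V\to U$ is a cover, then $\operatorname{sd}V\ge q$.*
2. *If $\operatorname{sd}U'\ge q'$, then $\operatorname{sd}(U\times U')\ge q+q'$.*
3. *If $f:V\to U$ is a smooth projective family of curves, then $\operatorname{sd}V\ge q+1$.*

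*Proof.* Part 1 follows from the projection formula and Lemma 2.1. Part 2 is the Künneth formula.

For part 3, take $G$ and $L$ on $U$ as above, and an ample $M$ on $V$ generated by $r$ sections. For $t\ge1$ we have $f_*M^{-t}=0$, and $R^1f_*M^{-t}$ is a vector bundle. By Leray and Lemma 2.1, there is $m_0$ such that
$$H^{<q+1}\bigl(V,f^*(G^\vee\otimes L^{-m})\otimes M^{-t}\bigr)=0$$
for $m\ge m_0$ and $1\le t\le r$. By (K), this holds for all $t\ge1$. Take $t=m$, and note that $f^*G$ is generating and $f^*L\otimes M$ is ample. ∎

**Lemma 2.3.** *Let $F$ be a vector bundle on an orbifold $X$. Let $Z_1\supset Z_2\supset\cdots$ be closed substacks, eventually empty, such that $Z_c\setminus Z_{c+1}$ is smooth of pure codimension $c$. Suppose that each component $S$ of $Z_c\setminus Z_{c+1}$ has a cover $S'$ on which the conormal bundle of $S$ is a sum of line bundles $B_1\oplus\dots\oplus B_c$, and that*
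$$H^{<q+1-c}\bigl(S',F\otimes B_1^{-b_1}\otimes\dots\otimes B_c^{-b_c}\bigr)=0\qquad\text{for all } b_e\ge1 .$$
*Then $H^i(X,F)\to H^i(X\setminus Z_1,F)$ is bijective for $i<q$ and injective for $i=q$.*

*Proof.* Let $I$ be the ideal of $S$ in $X\setminus Z_{c+1}$, and let $N$ be its normal bundle. The local cohomology sheaves $\mathcal H^j_S(F)$ vanish for $j\ne c$. The sheaf $\mathcal H^c_S(F)$ is the increasing union of the sheaves $\mathcal Ext^c(\mathcal O/I^m,F)$. The successive quotients are
$$\mathcal Ext^c(I^m/I^{m+1},F)=F|_S\otimes\det N\otimes(\operatorname{Sym}^mN^\vee)^\vee,\qquad m\ge0 .$$
On $S'$ these become sums of the bundles in the hypothesis. Cohomology commutes with filtered colimits, so
$$H^i_S(X\setminus Z_{c+1},F)=H^{i-c}\bigl(X\setminus Z_{c+1},\mathcal H^c_S(F)\bigr)=0\quad\text{for } i\le q .$$
Remove the strata in order of decreasing codimension, using the long exact sequence of local cohomology at each step. ∎

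## 3. The Serre depth of moduli stacks of curves

Fix $(g,n)$. In this section the characteristic of $k$ is zero or sufficiently large in terms of $(g,n)$. Then the finitely many moduli stacks that occur are orbifolds, and the gluing maps onto strata are covers.

**Lemma 3.1.** *Each cotangent line bundle $\psi_j$ is ample on $\mathcal M_{g,n}$.*

*Proof.* For $g\le1$ the coarse space is affine. For $g\ge2$ the morphism $\mathcal M_{g,n}\to\mathcal M_{g,1}$ is affine, so we may take $n=1$.

Keel [Ke, Theorem 0.4] proved that $\psi$ is nef and big on the coarse space of $\overline{\mathcal M}_{g,1}$, and that every subvariety on which it is not big lies in the boundary. By Nakamaye's theorem, in the form proved in [Bi] for arbitrary projective schemes, the union of these subvarieties is the augmented base locus of $\psi$. Hence, for an ample $H$ and a suitable $m>0$, the bundle $\psi^m\otimes H^{-1}$ is globally generated on $\mathcal M_{g,1}$. So $\psi$ is ample there. ∎

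Let $\Gamma$ be a stable graph of type $(g,n)$ with $c\ge1$ edges. The corresponding locally closed stratum $S_\Gamma\subset\overline{\mathcal M}_{g,n}$ has codimension $c$. It has the finite étale cover
$$\mathcal M_\Gamma=\prod_v\mathcal M_{g_v,n_v},\qquad\text{with all } n_v\ge1\text{ and }\sum_v(g_v-1)=g-1-c. \tag{2}$$
On $\mathcal M_\Gamma$ the conormal bundle is $\bigoplus_e\psi_{e'}\otimes\psi_{e''}$, where $e'$ and $e''$ are the halves of the edge $e$. By Lemma 3.1, each summand is semiample. Their tensor product is ample, because every vertex meets an edge.

**Theorem 3.2.** *We have $\operatorname{sd}\mathcal M_g\ge g-2$, and $\operatorname{sd}\mathcal M_{g,n}\ge g-1$ for $n\ge1$.*

*Proof.* We use induction on $g$, and then on $n$. For $g\le1$ there is nothing to prove.

*The case $n=0$.* Let $G$ be generating and $L$ ample on $X=\overline{\mathcal M}_g$. Every vertex of a boundary graph has genus less than $g$. By induction, (2) and Lemma 2.2, we have $\operatorname{sd}\mathcal M_\Gamma\ge g-1-c$.

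By Lemma 2.1, the bundle $F=G^\vee\otimes L^{-m}$ therefore satisfies the hypothesis of Lemma 2.3 with $q=g-2$ when $m\gg0$. As $X$ is proper, $H^{<g-2}(X,F)=0$ for $m\gg0$. Hence $H^{<g-2}(\mathcal M_g,F)=0$ for $m\gg0$, as required.

*The case $n\ge1$.* Let $X=\mathcal C_g^n$ be the $n$-th fibre power of the universal curve over $\mathcal M_g$. By Lemma 2.2, $\operatorname{sd}X\ge g-2+n\ge g-1$.

Stratify $X\setminus\mathcal M_{g,n}$ according to which points coincide. A stratum of codimension $c$ is a copy of $\mathcal M_{g,n-c}$ with $n-c\ge1$. Its conormal bundle is a sum of bundles $\psi_j$. By induction its Serre depth is at least $g-1\ge g-c$. The preceding argument now applies with $q=g-1$. ∎

## 4. Bounding the poles

### Compactification

Let $Y\to\mathcal M_{g,n}$ be a finite étale cover over $\mathbb C$, with $g\ge2$. Take the root stack of $\overline{\mathcal M}_{g,n}$ that extracts an $r$-th root of every local branch of the boundary [MO, §4]. For sufficiently divisible $r$, Abhyankar's lemma extends $Y$ to a finite étale cover $X$ of this root stack.

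Thus $X$ is a proper orbifold and $D=X\setminus Y$ is a normal crossing divisor. In suitable étale charts, the map $X\to\overline{\mathcal M}_{g,n}$ is
$$(z_1,z_2,\dots)\mapsto(z_1^r,\dots,z_c^r,z_{c+1},\dots).$$
For $Y=\mathcal M_{g,n}$ we may take $X=\overline{\mathcal M}_{g,n}$.

Given a morphism $Y\to\mathcal M_{h,m}$, we may also assume that it extends to $X\to\overline{\mathcal M}_{h,m}$. Indeed, for sufficiently divisible $r$ it extends over the generic points of $D$, by stable reduction. A family of smooth pointed curves on the complement of a normal crossing divisor that extends stably over the generic points of the divisor extends stably everywhere [dJO, Mo]. The extension is unique, so this theorem can be applied on étale charts of $X$.

A stratum $S$ of $D$ of codimension $c$ in $X$ is proper and étale over some $S_\Gamma$. Put $S'=S\times_{S_\Gamma}\mathcal M_\Gamma$, which covers both $S$ and $\mathcal M_\Gamma$. On $S'$ the conormal bundle is $\bigoplus_eB_e$, with $B_e^r\cong\psi_{e'}\otimes\psi_{e''}$. By §3,
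$$\operatorname{sd}S'\ge g-1-c,\qquad\text{each } B_e\text{ is semiample},\qquad\mathcal O(-D)|_{S'}=\bigotimes_eB_e\text{ is ample}. \tag{3}$$

### Reduction modulo $p$

These data, together with any finite collection of further stacks, morphisms and bundles, have models over a finitely generated subring $R\subset\mathbb C$ that is smooth over $\mathbb Z$. Localize $R$ so that the finitely many properties in use hold on all fibres. These are smoothness, tameness, properness, normal crossings, being a cover, being generating, ampleness and semiampleness.

A *good reduction* is the fibre over an algebraic closure $k$ of the residue field at a closed point of $\operatorname{Spec}R$. By localizing further, we can make $p=\operatorname{char}k$ exceed any prescribed bound. In particular, we assume that Theorem 3.2 and (3) hold over $k$, and that $p$ exceeds the dimension of every variety in the collection. Since $R$ is smooth over $\mathbb Z$, the whole collection lifts to $W_2(k)$.

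**Proposition 4.1.** *Let $F$ be a vector bundle on $X$, over $\mathbb C$ or in a good reduction. For all $a\gg0$, the map*
$$H^i(X,F(aD))\to H^i(Y,F)$$
*is bijective for $i<g-2$ and injective for $i=g-2$.*

*Proof.* On each $S'$, apply Lemma 2.1 with $A=\mathcal O(-D)|_{S'}$, using (3). It shows that $F(aD)$ satisfies the hypothesis of Lemma 2.3 with $q=g-2$ for $a\gg0$. ∎

**Corollary 4.2.** *Let $F$ be a vector bundle on $X$ and let $i\le g-2$. If $H^i(Y_k,F_k)=0$ for one good reduction, then $H^i(Y,F)=0$.*

*Proof.* By Proposition 4.1, $H^i(X_k,F_k(aD_k))=0$ for all $a\gg0$. Semicontinuity on the proper, flat, tame model over $R$ gives $H^i(X,F(aD))=0$ for the same $a$. Finally, $H^i(Y,F)=\varinjlim_aH^i(X,F(aD))$. ∎

### Proof of Theorem D

Put $d=g-2\ge1$. As in Lemma 2.1, every vector bundle on $\mathcal M_g$ has a right resolution by restrictions of vector bundles on $\overline{\mathcal M}_g$. Proposition 4.1 and (R) give finite-dimensionality in degrees less than $d$.

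For degree $d$, consider the hyperelliptic locus $\mathcal H\subset\mathcal M_g$. It is a smooth closed substack of codimension $d$, and its coarse space is affine of positive dimension. Its generic stabilizer is generated by the hyperelliptic involution $\iota$, which acts by $-1$ on the normal bundle $N$.

Let $I$ be the ideal of $\mathcal H$ and put $\mathcal G=\mathcal Ext^d(\mathcal O/I^2,F)$. There is an exact sequence
$$0\to F|_{\mathcal H}\otimes\det N\to\mathcal G\to F|_{\mathcal H}\otimes\det N\otimes N\to0 .$$
At least one of the outer bundles has a nonzero $\iota$-invariant summand. The pushforward of that summand to the affine coarse space has full support, so its space of sections is infinite-dimensional. Higher cohomology vanishes on $\mathcal H$, and therefore $H^0(\mathcal G)$ is infinite-dimensional.

The sheaf $\mathcal O/I^2$ is Cohen–Macaulay of codimension $d$. It thus has a locally free resolution $0\to P_d\to\dots\to P_1\to P_0=\mathcal O$. Dualizing gives an exact sequence
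$$0\to F\to F\otimes P_1^\vee\to\dots\to F\otimes P_d^\vee\to\mathcal G\to0 .$$
Consequently
$$\dim H^0(\mathcal G)\le\dim H^d(F)+\sum_{j=1}^d\dim H^{d-j}(F\otimes P_j^\vee).$$
The sum on the right is finite by the first paragraph. Hence $H^d(F)$ is infinite-dimensional. ∎

## 5. Vanishing of Kodaira type

The next lemma is Raynaud's argument from [DI], in the logarithmic form used by Hara [Hr]. Serre depth takes the place of properness.

**Lemma 5.1.** *Let $V$ be a smooth quasi-projective scheme over $k$, with $\operatorname{char}k=p>\dim V$ and $\operatorname{sd}V\ge q$. Let $\Sigma$ be a simple normal crossing divisor, possibly empty, such that $(V,\Sigma)$ lifts to $W_2(k)$. Let $L$ be a line bundle such that $L^m(\Sigma)$ is ample for some $m\ge1$. Then*
$$H^j\bigl(V,\Omega^i_V(\log\Sigma)\otimes L^{-1}(-\Sigma)\bigr)=0\qquad\text{for } i+j<q .$$

*Proof.* Write $\Omega^i=\Omega^i_V(\log\Sigma)$, and let $\mathrm{Fr}$ be the absolute Frobenius. Let $P(a,b)$ be the assertion that $H^j(\Omega^i\otimes L^{-a}(-b\Sigma))=0$ whenever $i+j<q$. We claim that
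$$P(pa,b')\ \Longrightarrow\ P(a,\lceil b'/p\rceil). \tag{4}$$

Put $b=\lceil b'/p\rceil$ and $e=pb-b'$, so that $0\le e<p$. In the derived category of $\mathcal O_V$-modules,
$$\bigoplus_i\Omega^i[-i]\ \cong\ \mathrm{Fr}_*\Omega^\bullet\ \cong\ \mathrm{Fr}_*\bigl(\Omega^\bullet(e\Sigma)\bigr).$$
The first isomorphism is the logarithmic Deligne–Illusie theorem [DI, §4.2], which does not require properness. The second is induced by the inclusion [Hr, Lemma 3.3]. Locally, each added monomial has an exponent in $[-e,-1]$, which is nonzero modulo $p$, so the added monomials span an acyclic complex.

Tensor with $L^{-a}(-b\Sigma)$. The right side becomes a complex with terms $\mathrm{Fr}_*(\Omega^i\otimes L^{-pa}(-b'\Sigma))$. By $P(pa,b')$, its hypercohomology vanishes in degrees less than $q$. This proves (4).

Now write $p^\nu=mt+s$ with $0\le s<m$. Then $L^{p^\nu}(t\Sigma)=(L^m(\Sigma))^t\otimes L^s$. For large $\nu$, Lemma 2.1 gives $P(p^\nu,t)$, and $1\le t\le p^\nu$. Applying (4) $\nu$ times gives $P(1,1)$. ∎

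In proving Theorem E we may replace $Y$ by a finite étale cover. After adding a level structure, we may therefore assume that $Y$ is a smooth quasi-projective scheme. By Theorem 3.2 and Lemma 2.2, $\operatorname{sd}Y_k\ge q$ in a good reduction.

### Proof of Theorem E(1)

The line bundle $A$ extends to the smooth stack $X$. Lemma 5.1 with $\Sigma=\emptyset$ gives the vanishing on $Y_k$. Since $j\le q-1\le g-2$, Corollary 4.2 applies to $\Omega_X^i\otimes A^{-1}$. ∎

### Proof of Theorem E(2)

Let $\pi:C\to Y$ be the family classified by $\phi$, and let $\Sigma$ be the sum of its $m$ sections. Kodaira–Spencer theory gives $\phi^*T=R^1\pi_*(\omega_\pi^{-1}(-\Sigma))$, while $\pi_*(\omega_\pi^{-1}(-\Sigma))=0$. Hence
$$H^i(Y,\phi^*T)=H^{i+1}\bigl(C,\omega_\pi^{-1}(-\Sigma)\bigr), \tag{5}$$
and likewise over $k$.

Denote the points of $\mathcal C_h^{m+1}$ by $(x_0,\dots,x_m)$. The divisor $\sum_{j\ge1}\{x_j=x_0\}$ is relatively ample for the projection $x_0:\mathcal C_h^{m+1}\to\mathcal M_{h,1}$, and $\psi$ is ample on $\mathcal M_{h,1}$. The natural morphism $C\to\mathcal C_h^{m+1}$ is quasi-finite. Pulling back, we see that $\omega_\pi^l(\Sigma)$ is ample for $l\gg0$.

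By Lemma 2.2, $\operatorname{sd}C_k\ge q+1$. Lemma 5.1 and (5) give $H^{<q}(Y_k,\phi^*T)=0$. Choose $X$ so that $\phi$ extends. Then $\phi^*T$ extends to a vector bundle on $X$, and Corollary 4.2 completes the proof. ∎

## 6. The Hodge bundle

We now prove Theorem E(3). Choose $X$ so that $C'$ extends to a family of stable curves over $X$, and continue to write $\mathbb E$ for its Hodge bundle. We first prove vanishing on $X$, and then compare $X$ with $Y$.

### Vanishing on the compactification

For a smooth family of curves over $B$, the Gauss–Manin connection induces linear maps
$$\theta_j:\Omega_B^j\otimes\mathbb E\to\Omega_B^{j+1}\otimes\mathbb E^\vee .$$
Say that the family satisfies $(I_s)$ if $\theta_j$ is generically injective for all $j<s$.

This condition is preserved by dominant base change. At a general point the cotangent space $W$ is replaced by $W\oplus W'$, and $\theta_j$ is replaced, up to signs, by $\bigoplus_l\theta_{j-l}\otimes\mathrm{id}_{\Lambda^lW'}$.

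**Lemma 6.1.** *The family $C'/Y$ satisfies $(I_{g-1})$.*

*Proof.* Let $C_0$ be a fibre of the universal curve, with canonical bundle $K$. By the preceding remark, we may work with the cotangent space $W=H^0(K^2)$ of $\mathcal M_g$.

The fibre of $\mathbb E$ is $\bigoplus_\eta H^0(K\otimes\eta)$, where $\eta$ runs over a finite subgroup of $\operatorname{Pic}^0(C_0)$. Up to a scalar, the pairing $\mathbb E\otimes\mathbb E\to W$ defining $\theta$ is multiplication followed by the trace. It pairs the summand for $\eta$ only with the summand for $\eta^{-1}$, and does so by multiplication. We can therefore treat each $\eta$ separately.

Suppose that $\xi=\sum_lw_l\otimes\alpha_l\in\Lambda^jW\otimes H^0(K\otimes\eta)$ is killed by $\theta_j$. Then
$$\sum_lw_l\wedge(\alpha_l\beta)=0\qquad\text{for all }\beta\in H^0(K\otimes\eta^{-1}).$$
Let $x_0,\dots,x_j$ be general points of $C_0$. Since $j+1\le g-1\le h^0(K\otimes\eta^{-1})$, some $\beta$ vanishes at $x_1,\dots,x_j$ but not at $x_0$. Evaluating the alternating tensor above at $(x_0,\dots,x_j)$ gives
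$$\sum_lw_l(x_1,\dots,x_j)\,\alpha_l(x_0)=0 .$$
Thus $\xi$, viewed as a section of a line bundle on $C_0^{j+1}$, vanishes at a general point. So $\xi=0$. ∎

**Lemma 6.2.** *Let $B$ be a smooth complex projective variety. Let $C\to B$ be a generically smooth family of stable curves satisfying $(I_s)$. Then $H^{<s}(B,\mathbb E^\vee)=0$ and $H^{<s-1}(B,\mathbb E^\vee\otimes\mathbb E^\vee)=0$.*

*Proof.* Near a node, $C$ has the equation $xy=t$ with $t\ne0$ a function on $B$. Where it is singular, it is thus the total space of a deformation of a surface singularity of type $A$. So $C$ has rational singularities [El].

Let $B'\to C$ be a projective resolution that is an isomorphism over the smooth locus, and let $f:B'\to B$ be the induced map. Then $f_*\mathcal O=\mathcal O$ and $R^1f_*\mathcal O=\mathbb E^\vee$, and the other direct images vanish.

Choose a smooth complete intersection $B''\subset B'$ that is generically finite and surjective over $B$. The trace from $B''$ shows that $f^*$ is injective on the cohomology of any vector bundle $F$. The Leray sequence therefore gives
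$$0\to H^{j+1}(B,F)\to H^{j+1}(B',f^*F)\to H^j(B,F\otimes\mathbb E^\vee)\to0. \tag{6}$$

Let $\alpha$ be a regular $(j+1)$-form on $B'$, with $j<s$. Over the open set $B^\circ$ where the family is smooth, there is an exact sequence
$$0\to f^*\Omega_B^{j+1}\to\Omega_{B'}^{j+1}\to f^*\Omega_B^j\otimes\omega_f\to0 .$$
Let $\bar\alpha\in H^0(B^\circ,\Omega_B^j\otimes\mathbb E)$ be the image of $\alpha$.

The form $\alpha$ is closed, since $B'$ is projective. The Gauss–Manin connection $\nabla$ is the first differential for the filtration of $\Omega^\bullet_{B'}$ by forms from the base [KO]. Hence $\nabla\bar\alpha=0$, and in particular $\theta_j\bar\alpha=0$. By $(I_s)$, $\bar\alpha=0$.

It follows that $\alpha=f^*\beta$ for a form $\beta$ on $B^\circ$. This form is regular on $B$, being a constant multiple of the trace of $\alpha|_{B''}$. Thus $h^{j+1,0}(B')=h^{j+1,0}(B)$. Hodge symmetry and (6) with $F=\mathcal O$ give $H^j(B,\mathbb E^\vee)=0$.

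The pulled-back family over $B'$ also satisfies $(I_s)$. By what we have just proved, $H^{<s}(B',f^*\mathbb E^\vee)=0$. Now (6) with $F=\mathbb E^\vee$ gives the second assertion. ∎

Apply these lemmas to the components of a cover of $X$ by a smooth projective scheme. We obtain
$$H^{<g-2}(X,\mathbb E^\vee\otimes\mathbb E^\vee)=0. \tag{7}$$

### Removing the boundary

Let $S$ be a stratum of codimension $c$. At a node of a fibre over $S$, the stable family over $X$ has the equation $xy=t$, with $t$ invertible off $D$. So $t$ is a unit times a nonconstant monomial in the branches of $D$, and the node persists along $S$.

After replacing $S'$ by a further cover, we may therefore assume the following. The stack $S'$ is a smooth quasi-projective scheme. The dual graph $\Gamma'$ of the stable family is constant and trivialized on each component of $S'$. The normalization of the family is a disjoint union of smooth projective families $f_v:C_v\to S'$ with connected fibres. We work on one component of $S'$ at a time.

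We may also assume that each $f_v$ has a section $\sigma_v$. To arrange this, embed $C_v$ in a projective space. A general hypersurface of degree $l>\dim S'$ cuts out a smooth divisor. It contains no fibre, because containing a given curve imposes at least $l+1$ conditions. The divisor is thus a cover of $S'$ over which $f_v$ acquires a section.

These covers preserve (3). The normalization sequence gives
$$0\to H^1(\Gamma',\mathbb Z)\otimes\mathcal O_{S'}\to\mathbb E^\vee|_{S'}\to\bigoplus_vR^1f_{v*}\mathcal O\to0 .$$
Hence $(\mathbb E^\vee\otimes\mathbb E^\vee)|_{S'}$ has a finite filtration whose graded pieces have the form
$$Q=\bigotimes_{j=1}^{\ell}R^1f_{v_j*}\mathcal O,\qquad0\le\ell\le2 .$$

For such a piece, let $f:V\to S'$ be the fibre product of the $\ell$ families $C_{v_j}$. Let $\Sigma\subset V$ be the sum of the inverse images of their sections. It is an $f$-ample simple normal crossing divisor. Since $Rf_{v*}\mathcal O(-\sigma_v)=(R^1f_{v*}\mathcal O)[-1]$, the Künneth formula gives
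$$Rf_*\mathcal O(-\Sigma)=Q[-\ell].$$

Pass to a good reduction of all these data. By semicontinuity, we may choose it so that (7) still holds. By Lemma 2.2, $\operatorname{sd}V_k\ge g-1-c+\ell$.

Let $A$ be any ample line bundle on $S'_k$. Then $f^*A^m(\Sigma)$ is ample for $m\gg0$, so Lemma 5.1 gives
$$H^i(S'_k,Q\otimes A^{-1})=H^{i+\ell}\bigl(V_k,f^*A^{-1}(-\Sigma)\bigr)=0\qquad\text{for } i<g-1-c .$$
By (3), this applies in the one chosen reduction to every $A=\bigotimes_eB_e^{b_e}$ with all $b_e\ge1$.

Thus $\mathbb E^\vee\otimes\mathbb E^\vee$ satisfies the hypothesis of Lemma 2.3 on $X_k$, with $q=g-2$. Together with (7), this gives $H^{<g-2}(Y_k,\mathbb E^\vee\otimes\mathbb E^\vee)=0$. Corollary 4.2 completes the proof of Theorem E(3). ∎

### Proof of Theorem A

The bundle $\tau^*T_{\mathcal A_g}=\operatorname{Sym}^2\mathbb E^\vee$ is a direct summand of $\mathbb E^\vee\otimes\mathbb E^\vee$. The two vanishing statements follow from Theorem E(3) and E(2). The last assertion follows from Theorem D. ∎

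## 7. Deformations

For a smooth Deligne–Mumford stack $Y$, the liftings of a deformation across a small extension, when they exist, are acted on transitively by $H^1(Y,T_Y)$. The liftings of a morphism $\phi:Y\to Z$ with given source and target form a torsor under $H^0(Y,\phi^*T_Z)$. By induction on the length of the Artin algebra, $\phi$ is therefore absolutely rigid provided that
$$H^1(Y,T_Y)=H^1(Z,T_Z)=H^0(Y,\phi^*T_Z)=0. \tag{8}$$

### Proof of Theorem B

*The targets.* The rigidity of $\mathcal A_h$ for $h\ge3$ follows from known theorems; compare also [Oh]. Let $A$ be the moduli scheme with full level $4$ structure. Let $\overline A$ be a smooth projective toroidal compactification with normal crossing boundary $\partial$.

The logarithmic Calabi–Vesentini theorem [Pe, Theorem 4.3] gives $H^1(\overline A,T(-\log\partial))=0$. Lan [La] proved that, for canonical extensions of automorphic bundles, restriction from $\overline A$ to $A$ is bijective on $H^i$ for $i<h-1$. The bundle $T(-\log\partial)$ is the canonical extension of $T_A$, so $H^1(A,T_A)=0$.

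Both $\mathcal A_h$ and the stack $\mathcal N_h$ of symmetric theta divisors have finite étale covers by disjoint copies of $A$. So both have $H^1(T)=0$.

If a finite étale cover of $\mathcal M_g$ maps quasi-finitely to $\mathcal M_h$, then $h\ge g\ge4$. In that case $H^1(\mathcal M_h,T)=0$ by Theorem A.

*The sources and the morphisms.* For $g\ge4$, Theorem E(2) gives $H^1(Y,T_Y)=0$ for every finite étale cover $Y$ of $\mathcal M_g$, including $\mathcal S_g$. It also gives $H^0(Y,\phi^*T_{\mathcal M_h})=0$ for every quasi-finite $\phi$. Covering morphisms are quasi-finite by the theorem of de Franchis.

For the Torelli and spin-Torelli morphisms, $\phi^*T_Z=\operatorname{Sym}^2\mathbb E^\vee$, and Theorem E(3) applies.

For the stack $\mathcal R_g$ of étale double covers $C'\to C$, add a level $3$ structure on $C'$. This gives a scheme that is finite étale over both $\mathcal R_g$ and $\mathcal M_g$. On it, the pullback of $T_{\mathcal A_{g-1}}$ is the symmetric square of the anti-invariant part of the dual Hodge bundle of $C'$. Theorem E(2) and E(3) apply there, and the vanishing descends to $\mathcal R_g$. This proves (8) in every case.

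*Genus three.* Here $d\tau$ is an injective map of bundles of rank $6$. By Max Noether's theorem, its cokernel $Q$ is supported exactly on the hyperelliptic divisor $\mathcal H$.

The hyperelliptic involution acts trivially on $\operatorname{Sym}^2\mathbb E^\vee|_{\mathcal H}$, and hence on its quotient $Q|_{\mathcal H}$. Since $\mathcal H$ has an affine coarse space, $H^0(Q)$ surjects onto $H^0(Q|_{\mathcal H})\ne0$. As $H^0(\tau^*T_{\mathcal A_3})=0$, we get
$$\ker\bigl(H^1(\mathcal M_3,T)\to H^1(\mathcal M_3,\tau^*T_{\mathcal A_3})\bigr)=H^0(Q)\ne0 .$$
A nonzero element of this kernel is a nontrivial first-order deformation of $\mathcal M_3$ to which $\tau$ extends. ∎

### Proof of Theorem C

If $g\le1$ or $(g,n)=(2,0)$, the coarse space is affine, so $H^1(T)=0$. If $g\ge4$, or $g=3$ and $n\ge1$, then $H^1(T)=0$ by Theorem E(2). Theorem A gives $H^1(\mathcal M_3,T)\neq0$. Two cases remain.

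*The case $(g,n)=(2,1)$.* Let $\pi:\mathcal M_{2,1}\to\mathcal M_2$ be the universal curve. Push forward the sequence $0\to T_\pi\to T\to\pi^*T_{\mathcal M_2}\to0$. The connecting map is the Kodaira–Spencer isomorphism, so
$$\pi_*T=0,\qquad R^1\pi_*T=\mathbb E^\vee\otimes T_{\mathcal M_2}.$$
The hyperelliptic involution acts by $-1$ on $\mathbb E^\vee$ and trivially on $T_{\mathcal M_2}$. Hence $H^1(\mathcal M_{2,1},T)=H^0(\mathcal M_2,\mathbb E^\vee\otimes T_{\mathcal M_2})=0$.

*The case $g=2$, $n\ge2$.* The morphism $\mathcal M_{2,n}\to\mathcal M_{2,1}$ is affine, and $\mathcal M_{2,1}$ is a family of curves over a stack with affine coarse space. So $H^2$ vanishes for all coherent sheaves on $\mathcal M_{2,n}$, and $H^1$ is right exact.

Curves that cover an elliptic curve are dense in $\mathcal M_2$. Choose such a curve $C$ with $\operatorname{Aut}C=\{1,\iota\}$. Choose a nonconstant map $f:C\to E$ to an elliptic curve, translated so that $f\circ\iota=-f$. Choose distinct nonzero points $t_2,\dots,t_n\in E$ with $2t_2\ne0$. The locus
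$$\{(x_1,\dots,x_n)\in C^n:\ f(x_j)=f(x_1)+t_j\ \text{ for } j\ge2\}$$
is finite and surjective over the first factor. It avoids all diagonals and is disjoint from its image under $\iota$.

A reduced one-dimensional component $Z$ of this locus is therefore a closed substack of $\mathcal M_{2,n}$, lying over the point $[C]$ of $\mathcal M_2$. Since $Z$ is a projective curve dominating $C$, we have $H^1(Z,\mathcal O_Z)\ne0$. The differential of the forgetful morphism gives a surjection
$$T_{\mathcal M_{2,n}}\to T_{\mathcal M_2}|_Z\cong\mathcal O_Z^{\oplus3}.$$
By right exactness, $H^1(\mathcal M_{2,n},T)\ne0$. ∎
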